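\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Si}{\Sigma}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Curvature estimates without two-sidedness]{Curvature estimates for one-sided stable free boundary minimal hypersurfaces in four-manifolds}
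\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniform curvature estimates for immersed stable free boundary minimal hypersurfaces of bounded area in Riemannian $4$-manifolds, without assuming that the hypersurfaces are two-sided. This removes the two-sidedness hypothesis from the estimates of Guang, Li and Zhou in ambient dimension four. It had previously been removed only for surfaces, using the work of Ros. The estimates follow from a Bernstein theorem: a complete stable minimal hypersurface immersed in $\R^4$ with cubic area growth is flat, whether or not it is assumed to be two-sided. Our proof rests on the solvability of a Dirac equation.
\end{abstract}

\maketitle

\section{Introduction}

Let $M^{n+1}$ be a Riemannian manifold and let $N\subset M$ be an embedded hypersurface. The critical points of area among immersed hypersurfaces $\Si$ with $\partial\Si\subset N$ are the \emph{free boundary minimal hypersurfaces}, and those with non-negative second variation are called \emph{stable} (Definition \ref{D:stable}). This notion does not require $\Si$ to be two-sided, that is, to carry a global unit normal. This paper has two aims. The first is a curvature estimate (Theorem \ref{T:main}) for stable free boundary minimal hypersurfaces in $4$-manifolds which allows them to be one-sided. The second is the Bernstein theorem in $\R^4$ (Theorem \ref{T:bernstein}) on which the estimate depends.

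For two-sided stable hypersurfaces of bounded area, interior curvature estimates are due to Schoen, Simon and Yau \cite{SSY} for $n\le5$. The case $n=6$ is due to Schoen and Simon \cite{SS} for embeddings and to Bellettini \cite{Bel} for immersions. Guang, Li and Zhou \cite[Theorems 1.1 and 4.1]{GLZ} carried the estimates of \cite{SSY,SS} up to the free boundary. The two-sided stable Bernstein problem has since been solved in $\R^4$, $\R^5$, $\R^6$ and $\R^7$ \cite{CL,CLMS,Maz,HLW}. As Bellettini, Li, Parise and Sarnataro observe in \cite{BLPS}, where a free boundary regularity theory in all dimensions is developed, it follows that the estimate of \cite{GLZ} holds for two-sided immersions with $2\le n\le 6$ and no area bound.

The hypothesis that remains is two-sidedness. For $n=2$ it can be dropped, as noted in \cite{GLZ}, because Ros \cite{Ros} showed that $\R^3$ contains no complete one-sided stable minimal surface. To our knowledge nothing comparable was known for $n\ge3$, even in the interior and with an area bound. We settle the case $n=3$ under the area bound of \cite{GLZ}. Below, $B(p,R)$ is a geodesic ball of $M$.

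\begin{theorem}\label{T:main}
Let $M^4$ be a closed Riemannian manifold and let $N\subset M$ be a closed embedded hypersurface, possibly empty. There is $R_0>0$ with the following property. Let $p\in M$ and $0<R<R_0$, and let $(\Si,\partial\Si)\looparrowright(B(p,R),N\cap B(p,R))$ be a stable free boundary minimal hypersurface, one-sided or two-sided, whose immersion into $B(p,R)$ is a proper map. If $\Area(\Si)\le C_0R^3$, then
\[
|A^\Si|^2\le \frac{C_1}{R^2}\quad\text{on }\Si\cap B(p,R/2),
\]
where $C_1$ depends only on $C_0$, $M$ and $N$.
\end{theorem}

Together with \cite[Theorem 6.1]{GLZ}, this gives smooth subsequential convergence for compact immersed stable free boundary minimal hypersurfaces of bounded area in $(M^4,N)$, with no condition on their normal bundles. We deduce Theorem \ref{T:main} by blow-up and reflection from the following result.

\begin{theorem}\label{T:bernstein}
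Let $x:\Si^3\to\R^4$ be a complete, connected, stable minimal immersion, not assumed to be two-sided. If $\Area(x^{-1}(B_r))\le Cr^3$ for some $C$ and all $r>0$, then $\Si$ is a hyperplane.
\end{theorem}

On a one-sided hypersurface, stability can only be tested with functions that change sign together with the normal. This excludes $|A|$ and the tilt, the test functions of \cite{SSY,SS,Bel}. We show instead that stability makes a Dirac operator on $\Si$ coercive. As in Witten's proof of the positive mass theorem \cite{Wit}, the operator is then invertible. Deforming it, we obtain a Calder\'on--Zygmund type estimate for the Laplacian of $\Si$ (Theorem \ref{T:hessian}). This estimate rules out singular tangent cones at infinity for a suitable counterexample of least density. Smooth tangent cones are ruled out by an Euler characteristic count.

Several ingredients come from earlier work. The test fields in Lemma \ref{L:ineq} are the self-dual and anti-self-dual parts of those that Savo \cite{Savo}, following Ros \cite{Ros}, built from $1$-forms. The dimension bound in Lemma \ref{L:five} is due to C.~Li \cite{Li}; see also \cite{ACS}. The harmonic functions attached to ends are those of Cao, Shen and Zhu \cite{CSZ}. Inequality \eqref{E:tilt} below is a substitute for the tilt inequality of \cite{SS}. Spinors were used on \emph{two-sided} stable hypersurfaces by Bei and Pipoli \cite{BP} and by Stryker \cite{Str}.

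\begin{remark}
Branch points cannot be allowed in Theorem \ref{T:bernstein}. Henneberg's branched minimal surface is one-sided and stable, since its Gauss map is a conformal diffeomorphism onto a punctured projective plane. Its product with a line is stable, non-flat and has cubic area growth. In our proof the absence of branch points enters through Proposition \ref{P:solve}.
\end{remark}

Our results fall short of the two-sided theory in two respects: we keep the area bound, and we do not treat $4\le n\le6$. The argument is three-dimensional in several places. On the other hand, Section \ref{S:hessian} needs no area bound, and we expect the following, which we have not been able to prove.

\begin{conjecture}
Theorems \ref{T:main} and \ref{T:bernstein} hold without their area hypotheses.
\end{conjecture}

Section \ref{S:prelim} contains definitions and standard facts. Section \ref{S:hessian} establishes the estimate for the Laplacian. In Section \ref{S:curvature} we derive Theorem \ref{T:main} from Theorem \ref{T:bernstein}, and in Section \ref{S:bernstein} we prove Theorem \ref{T:bernstein}. Two propositions used there are proved in Sections \ref{S:decay} and \ref{S:flat}.

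\section{Stable free boundary minimal hypersurfaces}\label{S:prelim}

In this section we define stability and collect the standard tools. Areas are counted with multiplicity, and $\Si\cap B$ denotes the preimage of $B$ under the immersion.

\begin{definition}\label{D:stable}
An immersed hypersurface $(\Si,\partial\Si)\looparrowright(M,N)$ is a \emph{free boundary minimal hypersurface} if it is minimal and its conormal along $\partial\Si$ is orthogonal to $N$. It is \emph{stable} if
\[
\int_\Si |\nabla^\perp V|^2-|A^\Si|^2|V|^2-\Ric(V,V)\ \ge\ \int_{\partial\Si}A^N(V,V)
\]
for every compactly supported section $V$ of the normal bundle. Here $A^N$ is the second fundamental form of $N$, with the sign convention of \cite{GLZ}.
\end{definition}

For two-sided $\Si$ this is \cite[Definition 2.4]{GLZ}. For one-sided $\Si$ we do \emph{not} assume that the two-sided double cover is stable. The reflection principle \cite[Lemma 2.6]{GLZ} remains valid.

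\begin{lemma}\label{L:reflection}
If $\Si\looparrowright\R^4$ is a stable free boundary minimal hypersurface with boundary on a hyperplane $P$, then its double by reflection in $P$ is a stable minimal immersion without boundary.
\end{lemma}

\begin{proof}
The double is $C^1$ and minimal, hence smooth. The second variation of a normal field is the sum of the second variations of its restrictions to the two halves. Both are non-negative because $A^P=0$.
\end{proof}

We shall use the usual point selection argument. Suppose that $q_j\in\Si_j$, that $s_j|A|(q_j)\to\infty$, and that $\Si_j$ is proper over the closed ball of radius $s_j$ about the image of $q_j$. Maximize $|A|$ times the distance to the boundary of this ball, and rescale at the maximum point so that $|A|=1$ there. A subsequence converges smoothly, in the pointed sense, to a complete connected non-flat minimal immersion in $\R^4$, possibly with free boundary on a hyperplane (see \cite[Sections 4 and 6]{GLZ}). We call it a \emph{blow-up limit}. Compact subsets of the limit domain embed in $\Si_j$ for large $j$. Hence normal fields can be transplanted, and both stability and upper area bounds pass to the limit.

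Now let $x:\Si^3\to\R^4$ be a complete connected minimal immersion without boundary. We write $D$ for the Euclidean derivative, $\nabla$ for the induced connection, $A=-D\nu$, and $\|\cdot\|=\|\cdot\|_{L^2}$. Let $\widetilde\Si$ be the double cover of $\Si$ formed by the unit normals. A function or tensor on $\widetilde\Si$ is \emph{even} if it is invariant under $\nu\mapsto-\nu$, and \emph{odd} if it changes sign. Even objects live on $\Si$, while $\nu$ and $A$ are odd. Stability means that
\begin{equation}\label{E:Q}
Q(v):=\int_\Si|\nabla v|^2-|A|^2|v|^2\ge0\quad\text{for all compactly supported odd }v.
\end{equation}
Here $v$ may be vector-valued. Functions are even unless stated otherwise.

The Michael--Simon inequality \cite{MS} gives, for compactly supported $w$ and $q>3$,
\begin{equation}\label{E:sobolev}
\|w\|_{L^6}\le C\|\nabla w\|,\qquad \sup|w|\le C_q\Area(\{w\ne0\})^{\frac13-\frac1q}\|\nabla w\|_{L^q}.
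\end{equation}
It also shows that intrinsic balls of radius $r$ have area at least $cr^3$. So $\Si$ has infinite area, and cubic area growth forces $x$ to be proper. In that case the \emph{density}
\[
\Theta(\Si)=\lim_{r\to\infty}\frac{\Area(\Si\cap B_r)}{\omega_3r^3}
\]
bounds the area ratio of every ball, by monotonicity. Here $\omega_3=4\pi/3$.

\begin{lemma}\label{L:morrey}
Suppose that $\Si$ has cubic area growth. Let $\Omega_r\subset\Omega_{2r}$ be connected components of $\Si\cap B_r(y)$ and $\Si\cap B_{2r}(y)$. Then for $q>3$,
\[
\osc_{\Omega_r}u\le C(q,\Theta(\Si))\,r^{1-3/q}\|\nabla u\|_{L^q(\Omega_{2r})}.
\]
\end{lemma}

\begin{proof}
We may assume that $r=1$ and $\|\nabla u\|_{L^q(\Omega_2)}\le1$. For $p\in\Omega_1$, apply \eqref{E:sobolev} to $w=(1-|u-u(p)|-|x-x(p)|)_+$ on $\Omega_2$. It shows that $\Omega_2\cap\{|u-u(p)|<1\}$ has area at least $c(q)>0$. Since $u(\Omega_1)$ is an interval and $\Area(\Omega_2)\le 8\omega_3\Theta(\Si)$, the length of this interval is bounded.
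\end{proof}

\section{A Hessian estimate}\label{S:hessian}

In this section we prove our main analytic result, Theorem \ref{T:hessian}. Throughout, $\Si^3\to\R^4$ is a complete connected stable minimal immersion. No area bound is needed.

Identify $\R^4$ with the quaternions. Orient $\widetilde\Si$ so that $X\mapsto\bar\nu X$ is an orientation-preserving isometry from each tangent space onto the imaginary quaternions. The cross product and $\curl$ then reverse parity, and tangent vectors $X,Y$ satisfy
\begin{equation}\label{E:quat}
\bar XY=\ip XY-\bar\nu(X\times Y),\quad X\bar Y=\ip XY-(X\times Y)\bar\nu,\quad \bar X\nu=-\bar\nu X.
\end{equation}
We identify tangent fields with $1$-forms, and $\{e_i\}$ is a local oriented orthonormal frame.

Write a map $a:\Si\to\R^4$ as $a=\xi+v\nu$, where $\xi=a^T$ is even and $v$ is odd. Then
\begin{equation}\label{E:Da}
D_Xa=(\nabla_X\xi-vAX)+\ip{W(a)}{X}\nu,\qquad W(a):=A\xi+\nabla v .
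\end{equation}
Put $\Div a:=\Div\xi$ and $\curl a:=\curl\xi$. Since $A$ is symmetric and trace-free, $\Div a$, $\curl a$ and $W(a)$ are all bounded pointwise by a multiple of $|Da|$. Let $\cH\subset L^6$ be the completion of $C_c^\infty(\Si,\R^4)$ in the norm $\|Da\|$, and set
\[
E(a):=\|\Div a\|^2+\|\curl a\|^2 .
\]

\begin{lemma}\label{L:ineq}
For all $a,b\in\cH$,
\begin{gather}
\|Da\|^2\le E(a)+2\|W(a)\|^2,\label{E:I}\\
\Big|\int_\Si\ip{W(a)}{\curl b}+\ip{W(b)}{\curl a}\Big|\le\tfrac12E(a)^{1/2}E(b)^{1/2}.\label{E:II}
\end{gather}
\end{lemma}

\begin{proof}
By density we may take $a=\xi+v\nu$ smooth and compactly supported. Since $\Ric_\Si=-A^2$, Bochner's formula reads $\int|\nabla\xi|^2=E(a)+\int|A\xi|^2$. The Codazzi equation gives $\Div(A\xi)=\ip A{\nabla\xi}$, so $-\int v\ip A{\nabla\xi}=\int\ip{\nabla v}{A\xi}$. Inserting both facts in \eqref{E:Da}, we find
\[
\|Da\|^2=E(a)+2\|W(a)\|^2-Q(v),
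\]
which proves \eqref{E:I}.

The quaternion-valued functions $\bar\nu\xi$ and $\xi\bar\nu$ are odd. By \eqref{E:quat},
\[
D_X(\bar\nu\xi)=\bar\nu(\nabla_X\xi+AX\times\xi),\qquad D_X(\xi\bar\nu)=(\nabla_X\xi-AX\times\xi)\bar\nu .
\]
Since $\sum_i|Ae_i\times\xi|^2=|A|^2|\xi|^2-|A\xi|^2$, the values of $Q$ on these two functions are $E(a)\pm2\int T$, where $T=\sum_i\ip{\nabla_{e_i}\xi}{Ae_i\times\xi}$. At a point, choose the frame with $Ae_i=\lambda_ie_i$, and let $\xi_{j;i}=\ip{\nabla_{e_i}\xi}{e_j}$. By the Codazzi equation,
\begin{equation}\label{E:curlA}
\curl(A\xi)=\sum_{i,j}\lambda_j\xi_{j;i}\,e_i\times e_j .
\end{equation}
As $\lambda_1+\lambda_2+\lambda_3=0$, it follows that
\[
T=-\sum\epsilon_{ijk}\lambda_i\xi_{j;i}\xi_k=\sum\epsilon_{ijk}(\lambda_j+\lambda_k)\xi_{j;i}\xi_k=\ip{\curl(A\xi)}{\xi}+\ip{\curl\xi}{A\xi}.
\]
Hence $\int T=2\int\ip{A\xi}{\curl\xi}=2\int\ip{W(a)}{\curl a}$. Stability now gives
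\[
4\Big|\int\ip{W(a)}{\curl a}\Big|\le E(a),
\]
and \eqref{E:II} follows by polarization.
\end{proof}

\begin{proposition}\label{P:solve}
For every $f\in L^2(\Si)$ there is $a\in\cH$ with
\[
\Div a=f,\qquad\curl a=0,\qquad\|Da\|\le2\|f\|.
\]
\end{proposition}

\begin{proof}
Let $\mathcal L$ be the space of pairs consisting of an even $L^2$ function and an odd $L^2$ tangent field. For $0<|t|\le1$ define a bounded operator
\[
\cP_t:\cH\to\mathcal L,\qquad \cP_ta=(\Div a,\ \curl a+tW(a)).
\]
By Lemma \ref{L:ineq},
\begin{equation}\label{E:coercive}
\|\cP_ta\|^2\ge\tfrac12E(a)+t^2\|W(a)\|^2\ge\tfrac{t^2}2\|Da\|^2 .
\end{equation}
So $\cP_t$ is injective and has closed range.

We claim that $\cP_{1}$ and $\cP_{-1}$ are onto. By \eqref{E:quat} and \eqref{E:Da},
\begin{align*}
\textstyle\sum_i\bar e_iD_{e_i}a&=\Div a-\bar\nu(\curl a+W(a)),\\
\textstyle\sum_ie_iD_{e_i}\bar a&=\Div a-(\curl a-W(a))\bar\nu .
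\end{align*}
Thus, after isometric identifications of $\mathcal L$ with $L^2(\Si,\R^4)$, the operators $\cP_{\pm1}$ are the Dirac operators on the left. They are elliptic. Since $\Si$ is minimal, the formal adjoint of $\sum\bar e_iD_{e_i}$ is $-\sum e_iD_{e_i}$. An $L^2$ element orthogonal to the range of $\cP_{\pm1}$ therefore gives, after conjugation if necessary, a smooth $\psi\in L^2(\Si,\R^4)$ with $\cP_{\mp1}\psi=0$. For a cutoff function $\varphi$, \eqref{E:coercive} yields
\[
\|D(\varphi\psi)\|^2\le2\int|\nabla\varphi|^2|\psi|^2 .
\]
By completeness $\psi$ is constant, and so $\psi=0$ because the area is infinite. This proves the claim. By \eqref{E:coercive} and the method of continuity, $\cP_t$ is an isomorphism whenever $0<|t|\le1$.

Fix $t\in(0,1]$. Solve $\cP_ta=(f,0)$, and then solve $\cP_{-t}b=(0,W(a))$. By \eqref{E:coercive}, $E(a)\le2\|f\|^2$ and $E(b)\le2\|W(a)\|^2$. Since $\curl a=-tW(a)$ and $\curl b-tW(b)=W(a)$, inequality \eqref{E:II} gives
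\[
\|W(a)\|^2=\int\ip{W(a)}{\curl b}+\ip{W(b)}{\curl a}\le\|f\|\,\|W(a)\| .
\]
Hence $\|\curl a\|\le t\|f\|$, and $\|Da\|\le2\|f\|$ by \eqref{E:I}. A weak limit as $t\to0$ has the required properties.
\end{proof}

The tangential part of the solution is unique up to an element of
\[
\cK_0:=\{a^T: a\in\cH,\ E(a)=0\}.
\]
These fields are closed and coclosed, hence real analytic. We compare $\cK_0$ with the space $\cK$ of all even tangent fields $\xi$ such that $\Div\xi=0$ and $\curl\xi=\curl(A\xi)=0$.

\begin{lemma}\label{L:five}
We have $\cK_0\subset\cK$. If $\Si$ is one-sided, then $\dim\cK\le5$ and $\dim\cK_0\le2$.
\end{lemma}

\begin{proof}
If $E(a)=0$, then \eqref{E:II} shows that $W(a)$ is weakly closed. So $Aa^T$ is closed, and $\cK_0\subset\cK$.

Let $\Si$ be one-sided. Its principal curvatures are distinct at some point. Otherwise the odd function $\det A$ vanishes only where $A=0$, and its sign selects a unit normal elsewhere. The analytic set $\{A=0\}$ contains no surface: along such a surface $\nu$ would be a constant $e$, and the harmonic function $\ip xe$ would have the Cauchy data of a constant, making $\Si$ flat. So every loop can be moved off $\{A=0\}$, and $\Si$ would be two-sided.

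Take a smooth principal frame near a point with distinct principal curvatures. For $\xi\in\cK$, \eqref{E:curlA} shows that $\nabla\xi$ is diagonal in this frame, with entries $\mu_1,\mu_2,\mu_3$ whose sum is zero. For $j\neq i$, the Ricci identity for $(\nabla_{e_j}\nabla\xi)(e_i,e_i)-(\nabla_{e_i}\nabla\xi)(e_j,e_i)$ expresses $e_j(\mu_i)$ linearly in $\xi$ and the $\mu_k$. The trace condition then does the same for $e_i(\mu_i)$. So $(\xi_1,\xi_2,\xi_3,\mu_1,\mu_2)$ solves a fixed linear ODE along each curve. By analyticity, its value at one point determines $\xi$. Hence $\dim\cK\le5$.

The fields $c^T=\nabla\ip xc$ with $c\in\R^4$ form a $4$-dimensional subspace of $\cK$, because $Ac^T=-\nabla\ip\nu c$ and $\Si$ is not flat. For orthonormal $c_1,c_2$ we have $|c_1^T|^2+|c_2^T|^2\ge1$, so this subspace meets $L^6$ in at most a line. Since $\cK_0\subset L^6$, we get $\dim\cK_0+3\le5$.
\end{proof}

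\begin{definition}\label{D:hessian}
A function $u$ \emph{satisfies the Hessian estimate} with constant $\Lambda$ if there is $a\in W^{1,2}_{\rm loc}(\Si,\R^4)$ with
\begin{equation}\label{E:hessian}
a^T=\nabla u,\qquad\|Da\|+\|a\|_{L^6}\le\Lambda\|\Delta u\| .
\end{equation}
We say that $\Si$ satisfies the Hessian estimate if every $u\in C_c^\infty(\Si)$ does, with a common constant.
\end{definition}

This property is scale invariant. Since $\Si$ is complete, $C_c^\infty(\Si)$ is a core for $\Delta$. So if $\Si$ satisfies the Hessian estimate, then by weak compactness so does every $u$ with $u,\Delta u\in L^2$.

\begin{theorem}\label{T:hessian}
Let $\Si$ be one-sided and let $U\subset\Si$ be open and non-empty. Then all $u\in C_c^\infty(\Si)$ that vanish on $U$ satisfy the Hessian estimate with a constant $\Lambda=\Lambda(\Si,U)$.
\end{theorem}

\begin{proof}
Take $a$ from Proposition \ref{P:solve} with $f=\Delta u$. Then $E(a-\nabla u)=0$, so $\xi:=a^T-\nabla u\in\cK_0$. On $U$ we have $\xi=a^T$, hence $\|\xi\|_{L^6(U)}\le C\|\Delta u\|$. Fix a linear map $\cK_0\to\cH$, $\xi\mapsto\hat\xi$, with $\hat\xi^T=\xi$. By analyticity $\|\cdot\|_{L^6(U)}$ is a norm on the finite-dimensional space $\cK_0$. Thus $\|D\hat\xi\|\le C\|\Delta u\|$, and $a-\hat\xi$ satisfies \eqref{E:hessian}.
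\end{proof}

\section{Curvature estimates}\label{S:curvature}

In this section we assume Theorem \ref{T:bernstein} and deduce Theorem \ref{T:main}, following the scheme of \cite[Section 4]{GLZ}.

\begin{proof}[Proof of Theorem \ref{T:main}]
\textbf{Step 1:} \textit{Area ratios.}
The interior monotonicity formula \cite[\S17]{Sim} and its free boundary version \cite[Theorem 3.4]{GLZ} apply regardless of two-sidedness. They provide $R_0$ and $C$, depending on $M$ and $N$, such that
\[
s^{-3}\Area(\Si\cap B(z,s))\le Ct^{-3}\Area(\Si\cap B(z,t))
\]
whenever $s<t<R_0$, $B(z,t)\subset B(p,R)$, and either $z\in N$ or $B(z,t)\cap N=\emptyset$. We claim that
\begin{equation}\label{E:ratio}
\Area(\Si\cap B(y,s))\le C'C_0s^3\quad\text{for }y\in B(p,3R/4),\ s<R/32 .
\end{equation}
Let $d=\dist(y,N)$. If $d\ge R/32$, the interior formula suffices. Otherwise let $z\in N$ be nearest to $y$, and put $t=\max(s,d)$. Then
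\[
B(y,t)\subset B(z,2t)\subset B(z,R/8)\subset B(p,R).
\]
We apply the interior formula at $y$ between $s$ and $t$ if $s<d$, and then the boundary formula at $z$ between $2t$ and $R/8$. This proves \eqref{E:ratio}.

\smallskip
\textbf{Step 2:} \textit{Blow-up.}
If the theorem fails, there are $\Si_j$, $p_j$, $R_j$ as in the statement, with the same $C_0$, and points $q_j\in\Si_j\cap B(p_j,R_j/2)$ with $R_j|A|(q_j)\to\infty$. Take a blow-up limit with $s_j=R_j/4$. It is complete, stable and non-flat, and it has cubic area growth by \eqref{E:ratio}. If it has a free boundary, we double it by Lemma \ref{L:reflection}. In either case we contradict Theorem \ref{T:bernstein}.
\end{proof}

\section{Proof of Theorem \ref{T:bernstein}}\label{S:bernstein}

In this section a \emph{counterexample} is a non-flat $\Si$ that satisfies the hypotheses of Theorem \ref{T:bernstein}. Every counterexample is one-sided, since complete two-sided stable minimal hypersurfaces in $\R^4$ are flat \cite{SSY,CL}. Moreover,
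\begin{equation}\label{E:two}
\Theta(\Si)>2 .
\end{equation}
Indeed, $\Si$ has a double point, because properly embedded hypersurfaces of $\R^4$ are two-sided. If $\Theta(\Si)\le2$, equality in the monotonicity formula would make $\Si$ a smooth cone about that point, and hence flat.

We need two propositions, whose proofs are given in Sections \ref{S:decay} and \ref{S:flat}.

\begin{proposition}\label{P:decay}
On every counterexample the function $|x||A|$ is unbounded.
\end{proposition}

\begin{proposition}\label{P:flat}
Let $\Si^3\to\R^4$ be a complete connected minimal immersion with cubic area growth that satisfies the Hessian estimate. If some tangent cone of $\Si$ at infinity is supported in a hyperplane, then $\Si$ is flat.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:bernstein}]
Suppose that counterexamples exist, and let $\Theta_0$ be the infimum of their densities.

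\smallskip
\textbf{Step 1:} \textit{A counterexample of least density.}
A blow-up limit of suitable rescalings of a minimizing sequence is a counterexample of density at most $\Theta_0$. So the infimum is attained, and $\Theta_0>2$.

We also have the following lower bound. Let $\Omega_j$ be stable minimal hypersurfaces properly immersed in $B_r(y)$, and let $q_j\in\Omega_j$ satisfy $x(q_j)\to y$ and $|A|(q_j)\to\infty$. Then
\begin{equation}\label{E:drop}
\liminf_{j\to\infty}\Area(\Omega_j)\ge\Theta_0\,\omega_3r^3 .
\end{equation}
Otherwise, by monotonicity, a blow-up limit with $s_j=|A|(q_j)^{-1/2}$ would be a counterexample of density less than $\Theta_0$.

\smallskip
\textbf{Step 2:} \textit{Gaining the Hessian estimate.}
Take a counterexample of density $\Theta_0$ and a small precompact open set $U$ in it. By Proposition \ref{P:decay} there are points $q_j$ with $|x(q_j)||A|(q_j)\to\infty$, and necessarily $|x(q_j)|\to\infty$. Let $\Si$ be a blow-up limit with $s_j=|x(q_j)|/2$. It is again a counterexample of density $\Theta_0$.

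A function $u\in C_c^\infty(\Si)$ transplants to functions on the original counterexample which vanish on $U$ for large $j$. We apply Theorem \ref{T:hessian} to them, rescale, and take a weak limit of the resulting maps $a$. This shows that $\Si$ satisfies the Hessian estimate. From now on we work with this $\Si$.

\smallskip
\textbf{Step 3:} \textit{A singular tangent cone at infinity.}
By Proposition \ref{P:decay} again, there are $p_j\in\Si$ with $|x(p_j)||A|(p_j)\to\infty$. After passing to a subsequence, the hypersurfaces $\Si_j=|x(p_j)|^{-1}\Si$ converge as varifolds to a stationary cone $\bC$ of density $\Theta_0$. By Proposition \ref{P:flat}, $\bC$ is not supported in a hyperplane. The points where $\bC$ has density $\Theta_0$ form a linear subspace $S$, and $\bC$ is invariant under translation along $S$. This is a standard consequence of monotonicity.

The functions $y\mapsto\inf_{q\in\Si_j}(|x(q)-y|+|A|(q)^{-1})$ are $1$-Lipschitz and tend to zero at the origin. We may assume that they converge locally uniformly. Let $Z$ be the zero set of the limit. The curvature of $\Si_j$ is locally uniformly bounded away from $Z$, and it blows up along the whole sequence at each point of $Z$. The set $Z$ contains the origin and a unit vector, and $Z\subset S$ by \eqref{E:drop}. Therefore $\dim S$ is $1$ or $2$.

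Over $\R^4\setminus Z$, a further subsequence of $\Si_j$ converges smoothly to a proper minimal immersion with varifold $\bC$. Let $X$ be its part over $\R^4\setminus S$. It is tangent to $S$ and to the radial direction, which leaves two possibilities.
\begin{itemize}
\item If $\dim S=1$, then $X$ is the product of $S$ with a cone over closed geodesics of $S^2$. So each component of $X$ is a finite cover of $P\setminus S$ for some hyperplane $P\supset S$.
\item If $\dim S=2$, then $X$ is a disjoint union of $m=2\Theta_0>4$ half-hyperplanes $X_i=S+(0,\infty)\eta_i$. The unit vectors $\eta_i\in S^\perp$ need not be distinct. We identify each $X_i$ with $S\times(0,\infty)$.
\end{itemize}

Let $y\in Z$ and $r>0$. By \eqref{E:drop}, one component of $\Si_j\cap B_{2r}(y)$ carries all but $o(1)$ of the largest possible area $\Theta_0\omega_3(2r)^3$. Any component that meets $B_r(y)$ has area at least $\omega_3r^3$. So for large $j$ a single component contains $\Si_j\cap B_r(y)$. Lemma \ref{L:morrey} then gives, for $q>3$ and every function $w$,
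\begin{equation}\label{E:osc}
\osc_{\Si_j\cap B_r(y)}w\le C_q\,r^{1-3/q}\|\nabla w\|_{L^q(\Si_j\cap B_{4r}(y))}.
\end{equation}

\smallskip
\textbf{Step 4:} \textit{Matching along $Z$.}
Let $F\in C_c^\infty(X)$, transplant it to $F_j$ on $\Si_j$, and put $u_j=(1-\Delta)^{-1}F_j$. The norms $\|u_j\|_{W^{1,2}}$ and $\|\Delta u_j\|$ are bounded. So there are maps $a_j$ with $a_j^T=\nabla u_j$ and $\|Da_j\|+\|a_j\|_{L^6}\le C$. Along a subsequence, $u_j\to u$ smoothly and $a_j\to a$ weakly, locally away from $Z$. On $X$ we have
\[
(1-\Delta)u=F,\qquad a^T=\nabla u,\qquad Da\in L^2,\qquad a\in L^6.
\]
Since $X$ is totally geodesic, $u\in W^{2,2}(X)$. By \eqref{E:osc} with $q=6$:
\begin{itemize}
\item[(a)] at each point of $Z$, the function $u$ has one and the same limit along all components of $X$.
\end{itemize}
We claim further:
\begin{itemize}
\item[(b)] if $\dim S=2$, the traces on $S$ of the maps $a|_{X_i}$ agree almost everywhere on $Z$.
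\end{itemize}

To prove (b), fix a compact set $K\subset Z$ and a small $\delta>0$. Multiplying $a_j$ by a fixed cutoff that equals $1$ near $K$, we get maps $\tilde a_j$ bounded in $W^{1,2}$. Let $w_j=(1-\delta^2\Delta)^{-1}\tilde a_j$. The spectral theorem gives
\[
\|w_j-\tilde a_j\|\le C\delta,\qquad\|Dw_j\|\le C,\qquad\|\Delta w_j\|\le C\delta^{-1}.
\]
By the Hessian estimate $\|Dw_j\|_{L^6}\le C\delta^{-1}$, and interpolation yields $\int|Dw_j|^{7/2}\le C\delta^{-9/4}$.

Let $\{y_k\}$ be a maximal $\delta$-separated subset of $K$. It has at most $C\delta^{-2}$ points. Let $o_k$ be the oscillation of $w_j$ on $\Si_j\cap B_{2\delta}(y_k)$. The balls $B_{8\delta}(y_k)$ have bounded overlap. So for large $j$, \eqref{E:osc} with $q=7/2$ and H\"older's inequality give
\[
\sum_k o_k^{7/2}\le C\delta^{1/2}\delta^{-9/4}=C\delta^{-7/4},\qquad\sum_ko_k^2\le C\delta^{-6/7}\delta^{-1}.
\]
Consequently
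\[
\sum_k\inf_{c\in\R^4}\int_{\Si_j\cap B_{2\delta}(y_k)}|a_j-c|^2\le C\delta^2+C\delta^3\sum_ko_k^2\le C\delta^{8/7}.
\]
Letting $j\to\infty$, we obtain for all $i$ and $l$
\[
\int_{K\times(0,\delta)}\big|a|_{X_i}-a|_{X_l}\big|^2\le C\delta^{8/7}.
\]
Dividing by $\delta$ and letting $\delta\to0$ proves (b).

\smallskip
\textbf{Step 5:} \textit{The contradiction.}
We use that a $W^{1,2}$ solution of $(1-\Delta)U=G$ on $\R^3$, with $G\in C_c^\infty$, is zero if $G=0$ and is everywhere positive if $0\ne G\ge0$.

\textit{Case 1: $\dim S=1$, or $\dim S=2$ and $Z\neq S$.}
In the second situation the limit immersion is smooth near a point of $S\setminus Z$, so the $X_i$ come in opposite pairs. Thus in both situations $\bC$ is a sum of distinct hyperplanes $P_1,P_2,\dots$ containing $S$, with multiplicities, and there are at least two of them. Let $U_l$ and $G_l$ be the functions on $P_l\setminus S$ obtained by averaging $u$ and $F$ over the sheets of $X$ that cover $P_l\setminus S$.

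We claim that $U_l\in W^{1,2}(P_l)$ solves $(1-\Delta)U_l=G_l$ on all of $P_l$. If $\dim S=1$, this holds because a line has zero capacity in $\R^3$. If $\dim S=2$, then $U_l$ is of class $W^{2,2}$ on each side of $S$ and is smooth across $S\setminus Z$. By (a) and (b), the two traces of $U_l$ and of $\nabla U_l$ agree almost everywhere on $Z$. Hence $U_l\in W^{2,2}(P_l)$, and the claim follows.

Choose $0\neq F\ge0$ supported in a component of $X$ that belongs to $P_1$. Then $U_1(0)>0$ and $U_2\equiv0$. This contradicts (a) at the origin.

\textit{Case 2: $\dim S=2$ and $Z=S$.}
Since $m>3$ and $\dim S^\perp=2$, there are numbers $c_i$, not all zero, with $\sum c_i=0$ and $\sum c_i\eta_i=0$. We may assume that $c_1=1$. Choose $0\ne F\ge0$ supported in $X_1$, and put $U=\sum c_i\,u|_{X_i}$ on $S\times(0,\infty)$. The trace of $U$ vanishes by (a). Its normal derivative is $\sum c_i\ip{a|_{X_i}}{\eta_i}$, whose trace vanishes by (b). So the extension of $U$ by zero lies in $W^{2,2}(\R^3)$ and solves $(1-\Delta)U=F$. It must then be positive everywhere, which is absurd.
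\end{proof}

\section{Hypersurfaces with decaying curvature}\label{S:decay}

In this section we prove Proposition \ref{P:decay} by estimating $\dim\cK_0$ from both sides.

\begin{proof}[Proof of Proposition \ref{P:decay}]
Suppose that $\Si$ is a counterexample with $|A|\le C/r$, where $r=|x|$.

\smallskip
\textbf{Step 1:} \textit{The ends.}
Every sequence of blow-downs of $\Si$ has a subsequence that converges smoothly, away from the origin, to the cone over a closed minimal surface immersed in $S^3$. In particular $|\nabla r|\to1$ at infinity. So $\Si$ is the interior of a compact manifold $\overline\Si$, whose boundary $\Gamma$ is diffeomorphic to the link of any such cone. Let $k$ be the number of components of $\Gamma$, and let $b_i$ be the real Betti numbers of $\Si$. Since $\chi(\Gamma)=2\chi(\overline\Si)$,
\begin{equation}\label{E:euler}
1-b_1+b_2=\tfrac12\chi(\Gamma).
\end{equation}

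The field $Y=r\nabla r/|\nabla r|^2$ is the position field on a cone. Hence $\nabla Y=I+o(1)$ and $\nabla^2Y=o(1/r)$ at infinity, while $Y(r)=r$. Let $\alpha$ be a $1$-form that is invariant under the flow of $Y$ outside a compact set. Then $\nabla_Y\alpha=-\alpha\circ\nabla Y$, and differentiation gives $\nabla_Y\nabla\alpha=-(2+o(1))\nabla\alpha+O(|\alpha|/r)$. Integrating along the flow, we get
\begin{equation}\label{E:alpha}
|\alpha|+r|\nabla\alpha|\le Cr^{-3/4}\quad\text{for large }r.
\end{equation}
Every class in $H^1(\Si;\R)$ has a closed representative of this kind. The same is true on the ends of $\widetilde\Si$.

\smallskip
\textbf{Step 2:} \textit{$\dim\cK_0\ge b_1+k-1$.}
Let $\alpha$ be a closed form on $\Si$ satisfying \eqref{E:alpha}. Then $D\alpha$ and $\alpha/(1+r)$ lie in $L^2$, so $\alpha\in\cH$. There is no non-zero $L^2$ harmonic function on $\Si$, so $\Delta C_c^\infty$ is dense in $L^2$. Choose $u_j\in C_c^\infty$ with $\Div(\alpha+\nabla u_j)\to0$ in $L^2$. By Proposition \ref{P:solve} there are $\xi_j\in\cK_0$ such that $\alpha+\nabla u_j+\xi_j\to0$ in $L^6$. Hence $[\xi_j]\to-[\alpha]$ in the finite-dimensional space $H^1(\Si;\R)$. This shows that the linear map $\cK_0\to H^1(\Si;\R)$ is onto.

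Next let $\zeta$ be a smooth function that is constant on each end outside a compact set. By the Riesz theorem and \eqref{E:sobolev}, there is $w\in L^6$ with $\nabla w\in L^2$ such that $\zeta+w$ is harmonic. Put $\xi=\nabla(\zeta+w)\in L^2$. Since $A$ is bounded, Bochner's formula with a cutoff gives $D\xi\in L^2$. So $\xi\in\cH$, and $\xi$ is an exact element of $\cK_0$. Each end has infinite area, so $\xi=0$ only if $\zeta$ takes the same value on all ends. The kernel of $\cK_0\to H^1(\Si;\R)$ therefore has dimension at least $k-1$.

\smallskip
\textbf{Step 3:} \textit{$\dim\cK_0\le b_2$.}
The inequality $\Div(x^T/r^2)\ge r^{-2}$ implies Hardy's inequality $\|a/r\|\le2\|Da\|$ on $\cH$. Together with $|A|\le C/r$, it shows that $a\mapsto a^T$ is bounded on $\cH$. So each $\xi\in\cK_0$ lies in $\cH$, and $W(\xi)=A\xi$ is a smooth closed odd $1$-form in $L^2$.

The form $A\xi$ is exact on the ends of $\widetilde\Si$. Indeed, let $\alpha$ be a closed invariant form there. The integral of $A\xi\wedge\alpha$ over $\{r=s\}\subset\widetilde\Si$ does not depend on $s$. Averaging over $s\in[R,2R]$ and using \eqref{E:alpha}, we bound it by $CR^{-1/4}\|A\xi\|$, so it is zero. Exactness follows from Poincar\'e duality on the closed oriented surface $\{r=s\}$.

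Let $w$ be an odd primitive of $A\xi$ on the ends. By smooth compactness of the blow-downs, the part of each end of $\widetilde\Si$ in $\{2^i<r<2^{i+2}\}$ satisfies a Poincar\'e inequality with constant $C2^i$. As $\nabla w\in L^2$, consecutive mean values of $w$ on these annuli differ by $o(2^{-i/2})$. So they converge on each end. We subtract the limits from $w$, which keeps it odd. Then
\[
R^{-2}\int_{\{R<r<2R\}}w^2\to0\quad\text{as }R\to\infty.
\]
Multiply $w$ by a fixed cutoff so that it is defined on all of $\widetilde\Si$. It is then a limit of compactly supported odd functions in the Dirichlet norm, and $w\nu\in\cH$ by \eqref{E:Q}.

The form $z=A\xi-dw$ is closed, odd and compactly supported, and it depends linearly on $\xi$. Suppose that $z=dw'$ with $w'$ odd and compactly supported. Then $a=\xi-(w+w')\nu\in\cH$ satisfies $E(a)=0$ and $W(a)=0$. By \eqref{E:I} we get $a=0$, and so $\xi=0$. Thus $\cK_0$ injects into the first cohomology of compactly supported odd forms. The normal bundle of $\Si$ is its orientation bundle, so this space has dimension $b_2$ by Poincar\'e duality.

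\smallskip
\textbf{Step 4:} \textit{Conclusion.}
Steps 2 and 3 and \eqref{E:euler} give
\[
b_2+k-\tfrac12\chi(\Gamma)\le\dim\cK_0\le b_2 .
\]
Hence $\chi(\Gamma)\ge2k$. So every component of $\Gamma$ is a sphere, and $\dim\cK_0=b_2$. By Almgren's theorem \cite{Alm}, a minimal $2$-sphere immersed in $S^3$ is an equator. Therefore $\Theta(\Si)=k$, and $k\ge3$ by \eqref{E:two}. Since $\Si$ is non-orientable, $H_3(\overline\Si,\Gamma;\R)=0$, so $H_2(\Gamma;\R)$ injects into $H_2(\overline\Si;\R)$. We conclude that $\dim\cK_0=b_2\ge k\ge3$, contradicting Lemma \ref{L:five}.
\end{proof}

\section{Improvement of flatness}\label{S:flat}

It remains to prove Proposition \ref{P:flat}. The idea is that the Hessian estimate, applied to the height function, provides a way to choose the sign of $\nu$ outside a set of small capacity.

\begin{proof}[Proof of Proposition \ref{P:flat}]
Fix $p\in\Si$ and translate so that $x(p)=0$. Let $\Omega_r$ be the component of $\Si\cap B_r$ that contains $p$, and define
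\[
h(r)=\frac1r\min_{|e|=1}\sup_{\Omega_r}|\ip xe| .
\]
We shall find $\rho\in(0,1/8)$ and $\epsilon_0>0$ such that
\begin{equation}\label{E:improve}
h(r)\le\epsilon_0\quad\Longrightarrow\quad h(\rho r)\le\tfrac12h(r).
\end{equation}
This suffices. Varifold convergence of minimal hypersurfaces implies local Hausdorff convergence, so $h(r_j)\to0$ for some $r_j\to\infty$. Iterating \eqref{E:improve} gives $h(1)\le\rho^{-1}h(r_j)$ for large $j$. Hence $h(1)=0$, and $\Si$ is flat by analyticity.

To prove \eqref{E:improve}, rescale so that $r=1$. Put $\epsilon=h(1)\le1$, and let $e$ attain the minimum. Constants depend only on $\Theta(\Si)$ and $\Lambda$. Our cutoffs are radial functions of $x$ on one component, extended by zero. By minimality they have bounded gradient and Laplacian.

\smallskip
\textbf{Step 1:} \textit{A tilt inequality.}
The function $f=\ip xe$ is harmonic and $|f|\le\epsilon$ on $\Omega_1$. Let $\varphi$ be a cutoff supported in $\Omega_1\cap B_{3/4}$ and equal to $1$ on $\Omega_{1/2}$. Caccioppoli's inequality gives $\|\Delta(\varphi f)\|\le C\epsilon$. By the Hessian estimate there is $a$ with $a^T=\nabla(\varphi f)$ and $\|Da\|+\|a\|_{L^6}\le C\epsilon$. On $\Omega_{1/2}$ we have $a^T=e^T$, so $a=e+v\nu$ with $v$ odd. Therefore
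\begin{equation}\label{E:tilt}
\int_{\Omega_{1/2}}|\nabla v|^2+v^2|A|^2=\int_{\Omega_{1/2}}|Da|^2\le C\epsilon^2 .
\end{equation}

Fix a smooth function $\vartheta:\R\to[-1,1]$ with $\vartheta(-s)=-\vartheta(s)$, $\vartheta=0$ on $[0,1/4]$ and $\vartheta=1$ on $[1/2,\infty)$. Let $\pi$ be the orthogonal projection onto $e^\perp$. On $\Omega_{1/2}$ define
\[
\theta=\vartheta(v),\qquad b=\theta\,\pi\nu .
\]
The map $b$ is even and takes values in $e^\perp$. We have $|\theta|\le C\min(|v|,v^2)$, $|\nabla\theta|\le C\min(1,|v|)|\nabla v|$ and $|\pi\nu|=|e^T|\le|a|$. Hence $|b|\le|a|$ and $|Db|\le C|Da|$.

We claim that
\begin{equation}\label{E:eb}
|(e-b)^T|\le C|a|^{3/2}.
\end{equation}
This is clear where $|a|>1/2$. Where $|a|\le1/2$ we have $|v|=|a-e|\ge1/2$, so $\theta\nu=(a-e)/|a-e|$. This unit normal has negative $e$-component, so it equals $b-\sqrt{1-|b|^2}\,e$. Taking tangential parts gives $|(e-b)^T|\le|b|^2|e^T|\le|a|^3$.

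\smallskip
\textbf{Step 2:} \textit{The map $b$ is almost harmonic.}
Let $\phi\in W^{1,6}$ have compact support in $\Omega_{1/2}$. Testing the equation $\Delta\nu=-|A|^2\nu$ with $\theta\phi$, we find
\[
\int\nabla b\cdot\nabla\phi=\int(\nabla\theta\cdot\nabla\phi)\,\pi\nu-\phi\,\nabla(\pi\nu)\cdot\nabla\theta+|A|^2\theta\phi\,\pi\nu .
\]
The integrand on the right is at most $C|a||Da||\nabla\phi|+C|Da|^2|\phi|$. By H\"older's inequality, the area bound and \eqref{E:sobolev},
\begin{equation}\label{E:almost}
\Big|\int\nabla b\cdot\nabla\phi\Big|\le C\epsilon^2\big(\|\nabla\phi\|_{L^3}+\sup|\phi|\big)\le C\epsilon^2\|\nabla\phi\|_{L^6}.
\end{equation}

Let $\psi$ be a cutoff supported in $\Omega_{1/2}$ and equal to $1$ on $\Omega_{1/4}$. Put
\[
G=\psi b-2\nabla\psi\cdot\nabla b-b\Delta\psi,\qquad w=(1-\Delta)^{-1}G .
\]
Then $\|G\|\le C\epsilon$. By the Hessian estimate and \eqref{E:sobolev}, $\|Dw\|_{L^6}+\|w\|_{L^6}\le C\epsilon$. For any $\phi$ with $\phi,\Delta\phi\in L^2$, integration by parts and \eqref{E:almost} give
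\[
\Big|\int(\psi b-w)(1-\Delta)\phi\Big|=\Big|\int\nabla b\cdot\nabla(\psi\phi)\Big|\le C\epsilon^2\|\phi\|_{W^{1,6}}\le C\epsilon^2\|(1-\Delta)\phi\| .
\]
The last inequality is the Hessian estimate once more. Thus $\|\psi b-w\|\le C\epsilon^2$. Since also $\|\psi b-w\|_{L^6}\le C\epsilon$, interpolation yields
\begin{equation}\label{E:bw}
\|b-w\|_{L^4(\Omega_{1/4})}\le C\epsilon^{5/4}.
\end{equation}

\smallskip
\textbf{Step 3:} \textit{Tilting the hyperplane.}
Let $c=w(p)\in e^\perp$ and $0<\rho<1/8$. By Lemma \ref{L:morrey} with $q=6$, we have $|w-c|\le C\rho^{1/2}\epsilon$ on $\Omega_{2\rho}$. Write $e-c=(e-b)+(b-w)+(w-c)$. Then \eqref{E:eb} and \eqref{E:bw} give
\[
\|\nabla\ip x{e-c}\|_{L^4(\Omega_{2\rho})}\le C\epsilon^{3/2}+C\epsilon^{5/4}+C\rho^{5/4}\epsilon .
\]
We apply Lemma \ref{L:morrey} with $q=4$. Since $x(p)=0$ and $|e-c|\ge1$, we obtain
\[
h(\rho)\le C\rho^{1/2}\epsilon+C\rho^{-3/4}\epsilon^{5/4}.
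\]
Choosing first $\rho$ and then $\epsilon_0$ small proves \eqref{E:improve}.
\end{proof}

\end{document}
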